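\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\ve}{{\mathbf e}}
\newcommand{\vf}{{\mathbf f}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\title[White noise, scars and control on the 2-torus]{White noise, scars and the failure of control for Schr\"odinger operators on the 2-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On $\TT^2=\RR^2/2\pi\ZZ^2$, the Schr\"odinger equation with an $L^2$ potential can be observed from any non-empty open set. We show that a white noise potential destroys this property. Almost surely, every closed geodesic carries the entire limiting mass of a sequence of eigenfunctions, and a continuous weight gives observability at high energy if and only if it satisfies the geometric control condition. We also show that observability for all $L^p$ potentials forces a uniform $L^{p'}$ bound on eigenfunctions of the Laplacian. In particular it fails for some potential in $L^1$.
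\end{abstract}

\maketitle

\section{Introduction}

This note asks how rough a potential can be before the Schr\"odinger equation on the 2-torus stops being controllable from arbitrary sets. For a self-adjoint operator $H$ and a bounded localization function $W$, controllability in time $T$ is equivalent to the observability estimate
\begin{equation}\label{obs}
\|u\|_{L^2(\TT^2)}\le K\|We^{-itH}u\|_{L^2((0,T)\times\TT^2)} .
\end{equation}
For $H=-\Delta$ it holds for every $W\neq0$. This is due to Jaffard \cite{Ja} for continuous $W$ and to Burq--Zworski \cite{BZ} for measurable $W$. Bourgain--Burq--Zworski \cite{BBZ} proved it for $H=-\Delta+V$, $V\in L^2$, and continuous $W$. Le Balc'h--Martin \cite{LM} and Burq--Zhu \cite{BZh} allow rough $V$ and $W$ together. In none of these results does the position of $W$ relative to the geodesics matter.

We show that geometry becomes decisive for the most studied singular potential, spatial white noise. Give $\TT^2=\RR^2/2\pi\ZZ^2$ its normalized Lebesgue measure and put $e_\xi(x)=e^{i\xi\cdot x}$. Let $g_\nu$, $\nu\in\ZZ^2$, be standard complex Gaussians ($g_0$ real), independent apart from the relation $g_{-\nu}=\overline{g_\nu}$. Fix a radial $\vartheta\in C_c^\infty(\RR^2;[0,1])$ equal to $1$ near $0$ and set
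\[
V_N=\sum_\nu\vartheta(\nu/N)g_\nu e_\nu,\qquad
c_N=\sum_\nu\frac{\vartheta(\nu/N)^2}{1+|\nu|^2},\qquad
H_N=-\Delta+V_N+c_N .
\]
By Allez--Chouk \cite{AC} (see also Labb\'e \cite{La}), $H_N$ converges in probability, in the norm resolvent sense, to a self-adjoint operator $H$ which is bounded below and has compact resolvent. This is the \emph{Anderson Hamiltonian}.

\begin{thm}\label{t1}
For the Anderson Hamiltonian, almost surely, the following holds for all $W\in C(\TT^2)$ and all $T>0$.
\begin{enumerate}
\item If $W$ vanishes identically on some geodesic, then \eqref{obs} fails on every closed subspace of finite codimension.
\item Otherwise \eqref{obs} holds on the orthogonal complement of finitely many eigenfunctions.
\end{enumerate}
\end{thm}

In particular, for no $T$ can the equation be controlled from the complement of a thin strip. The obstruction is a sequence of exact eigenfunctions.

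\begin{thm}\label{t2}
Almost surely, for every closed geodesic $\gamma\subset\TT^2$ there are normalized eigenfunctions $u_n$ of the Anderson Hamiltonian, with eigenvalues tending to infinity, such that
\[
|u_n|^2dx\rightharpoonup\delta_\gamma ,
\]
where $\delta_\gamma$ is normalized arc length on $\gamma$. Their semiclassical measure is the average of the invariant probability measures on the two orientations of $\gamma$.
\end{thm}

The positive results in \cite{BBZ,BZ} rest on Zygmund's inequality \cite{Zy}, which is the case $q=4$ of
\begin{equation}\label{zyg}
\|\varphi\|_{L^q(\TT^2)}\le C_q\|\varphi\|_{L^2(\TT^2)}\quad\text{for all eigenfunctions $\varphi$ of $\Delta$.}
\end{equation}
Our last result shows that an inequality of this kind is also necessary.

\begin{thm}\label{t3}
Let $1\le p<\infty$ and suppose that \eqref{zyg} fails for $q=p'=p/(p-1)$. Then there is a real $V\in L^p(\TT^2)$, form bounded with respect to $-\Delta$ with relative bound zero, such that \eqref{obs} fails for $H=-\Delta+V$, for every $T$ and every continuous $W$ vanishing on $\{x_1=0\}$. In particular there is such a $V$ in $L^1(\TT^2)$.
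\end{thm}

\noindent
{\bf Remarks.} 1. For bounded potentials, all weak limits of $|u_n|^2dx$ on a torus are absolutely continuous \cite{AM,Bu}. Theorem \ref{t2} is the opposite extreme. It shows that quantum unique ergodicity fails for $H$, even in position space, and that $\|u_n\|_{L^q}\to\infty$ for every $q>2$. So some loss is unavoidable in Strichartz estimates for $H$ such as those of \cite{MZ}.

\noindent
2. Two earlier results are close to Theorem \ref{t2}. Maci\`a--Rivi\`ere \cite{MR} study concentration along closed geodesics of $\TT^2$ for perturbations whose size depends on the frequency. Kurlberg--Rosenzweig \cite{KR} find scars in momentum for a point scatterer, using the spacing of sums of two squares near values of a quadratic polynomial. Here one fixed random operator has scars in position on every closed geodesic.

\noindent
3. The mechanism is Bragg reflection. Among $M$ pairs of Fourier coefficients of the noise, some pair has any prescribed values of size $(\log M)^{0.4999}$. Such a pair couples two counter-propagating waves through a one dimensional Dirac operator whose mass vanishes on $\gamma$. The trapped state is the domain wall mode of Jackiw--Rebbi \cite{JR}; see Fefferman--Lee-Thorp--Weinstein \cite{FLW} for its role in periodic media. The rest of the noise is too weak to disturb this state, because sums of two squares have density only $(\log M)^{-1/2}$. The proof is unchanged if the noise is multiplied by a non-zero constant $\kappa$ and $c_N$ by $\kappa^2$.

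\noindent
4. Bourgain \cite{Bo} conjectured \eqref{zyg} for all $q<\infty$; see \cite{XZ} for recent progress. By Theorem \ref{t3}, extending \cite{BBZ} to all $p>1$ would prove that conjecture. We do not decide the range $1<p<2$ here. Nor do we address the wave equation with measurable localization, for which the conjecture of Burq--G\'erard \cite{BG} is open.

\section{Comparison with the free operator}\label{comp}

We first show that, near a given energy, $H$ is close to a shift of $-\Delta$ at any scale $\eta$ for which the number of nearby lattice points is well below $\eta^2$. For $z=E+i\eta$ put
\[
\sigma(z)=\sum_{\xi\in\ZZ^2}\Big(\frac1{|\xi|^2-z}-\frac1{1+|\xi|^2}\Big),\qquad s(z)=-\operatorname{Re}\sigma(z).
\]
The divisor bound gives
\begin{equation}\label{shift}
|s(z)|\le CE^{1/10},\qquad 1\le\eta\le E .
\end{equation}
Throughout, $c_0=10^{-3}$.

\begin{prop}\label{p:comp}
There is a constant $C$ with the following property. Let $E\ge0$, $\eta\ge C$, $z=E+i\eta$, and suppose that
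\begin{equation}\label{count}
\#\{\xi\in\ZZ^2:\ ||\xi|^2-E|\le t\eta\}\le\eta^{2-c_0}\,t^{1.1}\qquad\text{for all }t\ge1 .
\end{equation}
Then, with probability at least $1-C\eta^{-10}$,
\begin{equation}\label{res}
\eta\,\big\|(H-s(z)-z)^{-1}-(-\Delta-z)^{-1}\big\|_{L^2\to L^2}\le C\eta^{-c_0/6}.
\end{equation}
\end{prop}

The proof adapts the paracontrolled ansatz of \cite{GIP,AC}, with distance to the circle $|\xi|^2=E$ in place of frequency. It suffices to prove the statement for $H_N$, for all $N$ large depending on $z$, with constants independent of $N$ and $z$.

\subsection{Dyadic decomposition}
Write
\[
\eta^{-1}(H_N-s(z)-z)=D+X+c,\qquad D=\frac{-\Delta-z}\eta,\quad X=\frac{V_N}\eta,\quad c=\frac{c_N-s(z)}\eta .
\]
The symbol of $D$ satisfies $|D(\xi)|\ge1$. For $j\ge0$ let $\Pi_j$ be the Fourier projection onto $\Lambda_j=\{\xi:2^j\le|D(\xi)|<2^{j+1}\}$. By \eqref{count},
\begin{equation}\label{nj}
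n_j:=\#\Lambda_j\le3\eta^{2-c_0}2^{1.1j}.
\end{equation}
Let $\HH^a$ have norm $\|u\|_a^2=\sum_j4^{aj}\|\Pi_ju\|^2$. Then $D^{-1}:\HH^a\to\HH^{a+1}$ has norm at most $1$. Define
\[
X^+=\sum_{j>k}\Pi_jX\Pi_k,\qquad X^-=X-X^+,\qquad Y=X^-D^{-1}X^+-c .
\]
For fixed $N$ these are band matrices in the basis $e_\xi$. Put $\delta=\eta^{-c_0/3}$.

\begin{lem}\label{l:blocks}
With $J=\max(j,l)$,
\[
\EE\|\Pi_jX\Pi_l\|\le C\delta\,2^{0.56J},\qquad \EE\|\Pi_jY\Pi_l\|\le C\delta^2\,2^{0.12J}.
\]
\end{lem}

\begin{proof}
For a centered Gaussian matrix $Z$ of size $a\times b$, the non-commutative Khintchine inequality \cite[Theorem 4.1.1]{Tr} states that
\begin{equation}\label{nck}
\EE\|Z\|\le\big(2\log(a+b)\max(\|\EE ZZ^*\|,\|\EE Z^*Z\|)\big)^{1/2}.
\end{equation}
If $S\ge0$ has finite rank, Parseval's identity gives
\begin{equation}\label{dens}
\EE[XSX]\le\eta^{-2}\sum_\nu e_\nu Se_{-\nu}=\eta^{-2}\rho_S ,
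\end{equation}
where $\rho_S$ is multiplication by the diagonal $S(x,x)$ of the kernel of $S$. Since $\rho_{\Pi_j}=n_j$, the first estimate follows from \eqref{nj}--\eqref{dens}.

For the second, write
\[
\Pi_jX^-D^{-1}X^+\Pi_l=\sum_{k\ge j,\ k>l}Q_k(X,X),\qquad Q_k(X,X')=\Pi_jX\Pi_kD^{-1}X'\Pi_l .
\]

\emph{The fluctuation.} Let $X'$ be an independent copy of $X$. Jensen's inequality and the rotation $(X,X')\mapsto(X+X',X-X')/\sqrt2$ give
\[
\EE\|Q_k(X,X)-\EE Q_k(X,X)\|\le\EE\|Q_k(X,X)-Q_k(X',X')\|\le2\,\EE\|Q_k(X,X')\| .
\]
Condition on $X'$, and put $S=\Pi_kD^{-1}X'\Pi_l$ and $Z=\Pi_jXS$. This is an $n_j\times n_l$ Gaussian matrix, and by \eqref{dens},
\[
\|\EE_XZ^*Z\|\le\eta^{-2}n_j\|S\|^2,\qquad
\|\EE_XZZ^*\|\le\eta^{-2}\|\Pi_j\rho\,\Pi_j\|,\qquad \rho=\sum_{\zeta\in\Lambda_l}|Se_\zeta|^2 .
\]
The first estimate of the lemma gives $\EE\|S\|\le C\delta2^{-0.44k}$. A unit vector $u$ in the range of $\Pi_j$ has $|u|^2\le n_j$, so H\"older's inequality gives $\|\Pi_j\rho\,\Pi_j\|\le n_j^{1/p}\|\rho\|_{L^p}$. We take $p=10^4$. For each $x$, $(Se_\zeta)(x)$ is a centered Gaussian of variance at most $\eta^{-2}4^{-k}n_k$. Hence $\EE\|\rho\|_{L^p}\le C\eta^{-2}4^{-k}n_kn_l$. By \eqref{nck} and \eqref{nj},
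\[
\begin{split}
\EE\|Q_k(X,X')\|&\le C(\log\eta+J)^{\frac12}\Big(\eta^{-1}n_j^{\frac12}\,\delta2^{-0.44k}+\eta^{-2}2^{-k}n_j^{\frac1{2p}}(n_kn_l)^{\frac12}\Big)\\
&\le C\delta^22^{0.56J-0.44k}.
\end{split}
\]
The sum over $k\ge J$ is at most $C\delta^22^{0.12J}$.

\emph{The mean.} The matrix $\EE Y$ is diagonal, and its entry at $\zeta\in\Lambda_l$ is
\[
\frac1\eta\Big(\sum_{k>l}\ \sum_{\xi\in\Lambda_k}\frac{\vartheta((\xi-\zeta)/N)^2}{|\xi|^2-z}-c_N+s(z)\Big).
\]
As $N\to\infty$, uniformly for $|\zeta|\le\sqrt N$, this equals
\[
\frac i\eta\operatorname{Im}\sigma(z)-\frac1{\eta^2}\sum_{k\le l}\sum_{\xi\in\Lambda_k}\frac1{D(\xi)}+o(1).
\]
Since $\eta^{-1}\operatorname{Im}\sigma(z)=\eta^{-2}\sum_\xi|D(\xi)|^{-2}$, \eqref{nj} bounds the first two terms by $C\eta^{-c_0}2^{0.1l}$. If $|\zeta|>\sqrt N$, the entry is $O_z(\log N)$ while $2^l\ge N/C_z$. In both cases the entry is at most $C\delta^22^{0.12l}$ for large $N$.
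\end{proof}

\subsection{Solving the equation}

\begin{proof}[Proof of Proposition \ref{p:comp}]
Let
\[
\Theta=\sum_{j,l}\Big(2^{-0.6\max(j,l)}\|\Pi_jX\Pi_l\|+2^{-0.4(j+l)}\|\Pi_jY\Pi_l\|\Big).
\]
It dominates the norms of
\[
X^-:\HH^{0.6}\to\HH^0,\qquad X^+:\HH^0\to\HH^{-0.6},\qquad Y:\HH^{0.4}\to\HH^{-0.4}.
\]
Each block is a polynomial of degree at most two in Gaussian variables, so all moments of its norm are comparable \cite[\S3.2]{LT}. Lemma \ref{l:blocks} and Minkowski's inequality give $\EE\Theta^p\le C_p\delta^p$ for every $p\ge1$. Hence $\Theta\le\delta^{1/2}$ with probability at least $1-C\eta^{-10}$.

On that event, and for $f\in L^2$, consider the system
\[
v=D^{-1}(f-X^-v+Yu),\qquad u=v-D^{-1}X^+u .
\]
After substituting the first equation into the second, it is a fixed point problem on $\HH^{0.4}\times\HH^{0.6}$ whose linear part has norm $O(\Theta)$. So it has a solution, and $\|u-D^{-1}f\|\le C\Theta\|f\|$. The second equation gives $(D+X^+)u=Dv$ and $X^-v=X^-u+Yu+cu$. The first then becomes $(D+X+c)u=f$. Thus $\|(D+X+c)^{-1}-D^{-1}\|\le C\delta^{1/2}$, which is \eqref{res} for $H_N$.
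\end{proof}

\section{Trapping by two Fourier modes}\label{trap}

Every closed geodesic has the form $\gamma=\{y=0\}$, where
\[
y=\vf\cdot x-a\in\TT:=\RR/2\pi\ZZ,\qquad\vf\in\ZZ^2\text{ primitive},\quad a\in\RR .
\]
Let $\ve$ be $\vf$ rotated by $\pi/2$, and put $q=|\vf|^2$. Since $\vf$ is primitive, $4\nmid q$.

\subsection{One dimensional model}
For $A>0$ let
\[
\DD=\begin{pmatrix}-i\partial_y&\beta\\ \overline\beta&i\partial_y\end{pmatrix},\qquad\beta(y)=A(1-e^{iy}).
\]
This operator is self-adjoint on $L^2(\TT;\mathbb C^2)$, with domain $H^1$ and compact resolvent.

\begin{lem}\label{l:dirac}
For large $A$, $\DD$ has an eigenvalue $\mu\in(0,1)\setminus q^{-1}\ZZ$. Every normalized $U\in\ker(\DD-\mu)$ satisfies
\begin{equation}\label{conc}
\int_\TT|1-e^{iy}|^2|U|^2\le(1+A)/A^2 .
\end{equation}
\end{lem}

\begin{proof}
On $(-\pi,\pi)$ we have $\beta=-2iAe^{iy/2}\sin(y/2)$, and direct differentiation shows that
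\[
(\DD-\tfrac14)U_0=0,\qquad U_0=e^{4A\cos(y/2)}\big(e^{iy/4},\,e^{-iy/4}\big).
\]
Multiply $U_0$ by a fixed element of $C_c^\infty(-\pi,\pi)$ equal to $1$ near $0$. The result is a quasimode with exponentially small relative error, so $\DD$ has an eigenvalue $\mu$ tending to $1/4$ as $A\to\infty$. Since $4\nmid q$, we have $1/4\notin q^{-1}\ZZ$.

For $U=(u_+,u_-)$, integration by parts gives
\[
\|\DD U\|^2=\|U'\|^2+\|\beta U\|^2+2\operatorname{Re}\langle u_+,-i\beta'u_-\rangle\ge\|\beta U\|^2-A\|U\|^2 ,
\]
and \eqref{conc} follows.
\end{proof}

\subsection{Reduction to one dimension}
Fix $A$ and $\mu$ as in Lemma \ref{l:dirac}. For positive integers $m,k$ define
\begin{equation}\label{data}
\begin{gathered}
\xi_0=m\ve+k\vf,\qquad E=|\xi_0|^2,\qquad R=2qk,\\
P=R^{-1}(-\Delta-E),\qquad B=\beta(y)e_{2\xi_0}+\overline{\beta(y)}e_{-2\xi_0}.
\end{gathered}
\end{equation}
The real potential $B$ satisfies $|B|\le4A$. Let $I:L^2(\TT;\mathbb C^2)\to L^2(\TT^2)$ be the isometry
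\[
I(u_+,u_-)=e_{\xi_0}u_+(y)+e_{-\xi_0}u_-(y).
\]
We consider a sequence of pairs $(m,k)$, and omit its index.

\begin{prop}\label{p:trap}
Suppose that $k\to\infty$, $m/k^2\to\infty$, and that for every fixed $t$,
\begin{equation}\label{gap}
\Spec(P)\cap[-t,t]\subset q^{-1}\ZZ+[-o(1),o(1)] .
\end{equation}
Let $L$ be self-adjoint operators with compact resolvent such that
\begin{equation}\label{close}
\|(L-i)^{-1}-(P+B-i)^{-1}\|\to0 .
\end{equation}
Then $L$ has eigenvalues $\mu'\to\mu$. For any corresponding normalized eigenfunctions $u$ there is a normalized $U\in\ker(\DD-\mu)$ such that $\|u-IU\|\to0$ along a subsequence.
\end{prop}

\begin{proof}
The symbol of $P$ satisfies
\begin{equation}\label{chain}
P(\pm\xi_0+l\vf)=\pm l+l^2/2k .
\end{equation}
For a fixed trigonometric polynomial $\Phi=(\phi_+,\phi_-)$ we therefore have
\[
(P+B)I\Phi=I\DD\Phi+w+o(1),\qquad w=e_{3\xi_0}\beta\phi_++e_{-3\xi_0}\overline\beta\phi_- .
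\]
On the frequencies of $w$ the symbol of $P$ tends to infinity, so $P^{-1}w\to0$, and
\begin{equation}\label{test}
(P+B-\mu)(I\Phi-P^{-1}w)=I(\DD-\mu)\Phi+o(1).
\end{equation}
Approximating an eigenfunction of $\DD$ by $\Phi$ in $H^1$ gives $\dist(\mu,\Spec(P+B))\to0$. By \eqref{close}, $L$ has eigenvalues $\mu'\to\mu$.

Given $u$, put $v=(\mu'-i)(P+B-i)^{-1}u$. By \eqref{close},
\[
\|u-v\|\to0,\qquad\|(P+B-\mu)v\|\to0,\qquad\|Pv\|\le C .
\]
Let $\mathcal C=\{\pm\xi_0+l\vf:|l|\le k\}$ and $\Sigma_t=\{\xi:|P(\xi)|\le t\}$, with $t\ge1$ fixed.

We claim that eventually, if $\xi,\xi'\in\Sigma_t$ and $\langle Be_{\xi'},e_\xi\rangle\ne0$, then $\xi,\xi'\in\mathcal C$. After exchanging the two points if necessary, $\xi=\xi_0+\zeta$ and $\xi'=-\xi_0+\zeta-\epsilon\vf$ with $\epsilon\in\{0,1\}$. Then
\[
|\xi|^2-E=2\xi_0\cdot\zeta+|\zeta|^2,\qquad
|\xi'|^2-E=-2\xi_0\cdot\zeta+\epsilon R+|\zeta-\epsilon\vf|^2 .
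\]
Adding these gives $|\zeta|=O(k^{1/2})$. The first identity then gives $m|\ve\cdot\zeta|=O(k^{3/2})$, so $\ve\cdot\zeta=0$. Since $\vf$ is primitive, $\zeta=l\vf$ with $l=O(k^{1/2})$. This proves the claim.

Let $\Pi$ project onto the frequencies in $\Sigma_t\setminus\mathcal C$, and $\Pi^\infty$ onto those outside $\Sigma_t$. The claim says that $\Pi B=\Pi B\Pi^\infty$, and $\|\Pi^\infty v\|\le C/t$. With $c_1=\frac12\dist(\mu,q^{-1}\ZZ)$, \eqref{gap} gives
\[
c_1\|\Pi v\|\le\|(P-\mu)\Pi v\|\le o(1)+\|B\Pi^\infty v\|\le o(1)+C/t .
\]
The constants are independent of $t$, so the mass of $v$ outside $\mathcal C$ tends to zero.

On $\mathcal C$, \eqref{chain} gives $|P|\ge|l|/2$. Hence $v=I\widetilde U+o(1)$ with $\widetilde U$ bounded in $H^1$. Along a subsequence $\widetilde U\to U$ in $L^2$, with $\|U\|=1$. Pairing \eqref{test} with $v$ gives $\langle U,(\DD-\mu)\Phi\rangle=0$ for all $\Phi$, so $\DD U=\mu U$.
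\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}

Let $M$ be a large integer and put
\[
\ell=\log M,\qquad k=\lfloor\ell^{0.4999}\rfloor ,
\]
so that $R=2qk$ depends only on $M$. The following arithmetic lemma is proved in the appendix.

\begin{lem}\label{l:arith}
For large $M$ there is a set $\mathcal M\subset(M,2M]$ of at least $M/2$ integers with the following properties. For $m\in\mathcal M$, condition \eqref{count} holds with $E=q(m^2+k^2)$ and $\eta=R$. Condition \eqref{gap} holds as $M\to\infty$, uniformly in $m\in\mathcal M$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t2}]
Fix $\vf$, $a$ and a large $A$. For $m\in\mathcal M$ use the notation \eqref{data}, and let
\[
\mathcal K_m=\{\pm2\xi_0,\ \pm(2\xi_0+\vf)\}
\]
be the frequencies of $B$. These sets are pairwise disjoint. Let $\mathcal A_m$ be the event
\[
|g_{2\xi_0}-AR|\le1,\qquad|g_{2\xi_0+\vf}+ARe^{-ia}|\le1 .
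\]
The events $\mathcal A_m$ are independent and have the same probability
\[
p_M\ge e^{-CR^2}=M^{-o(1)},
\]
because $R^2=o(\log M)$.

Take an independent copy $g'$ of the noise. Let $H^{(m)}$ be the Anderson Hamiltonian obtained by replacing $g_\nu$ with $g'_\nu$ for $\nu\in\mathcal K_m$. It has the law of $H$, and almost surely
\[
H-H^{(m)}=\sum_{\nu\in\mathcal K_m}(g_\nu-g'_\nu)e_\nu .
\]
Let $\mathcal B_m$ be the event that \eqref{res} fails for $H^{(m)}$ at $z=E+iR$, or that $|g'_\nu|>R^{1/2}$ for some $\nu\in\mathcal K_m$. It is independent of $\mathcal A_m$. By Lemma \ref{l:arith} and Proposition \ref{p:comp}, its probability is $O(R^{-10})$.

Select $\lceil R/p_M\rceil$ elements of $\mathcal M$, which is possible for large $M$. The probability that $\mathcal A_m$ occurs for none of them is at most $e^{-R}$. The probability that $\mathcal A_m\cap\mathcal B_m$ occurs for one of them is $O(R^{-9})$. So, with probability tending to one as $M\to\infty$, some $\mathcal A_m\setminus\mathcal B_m$ occurs. Almost surely, this happens for infinitely many $M$.

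Along such a sequence put $s=s(E+iR)$ and
\[
L=R^{-1}(H-E-s),\qquad L'=R^{-1}(H^{(m)}-E-s).
\]
Then $\|L-L'-B\|=O(R^{-1/2})$ and $\|(L'-i)^{-1}-(P-i)^{-1}\|\to0$. The resolvent identity gives
\[
\begin{split}
&(L'+B-i)^{-1}-(P+B-i)^{-1}\\
&\qquad=\big(1-(L'+B-i)^{-1}B\big)\big((L'-i)^{-1}-(P-i)^{-1}\big)\big(1-B(P+B-i)^{-1}\big).
\end{split}
\]
Since $\|B\|\le4A$, \eqref{close} follows.

Proposition \ref{p:trap} now provides normalized eigenfunctions of $H$ of the form
\[
u=e_{\xi_0}u_+(y)+e_{-\xi_0}u_-(y)+o_{L^2}(1),
\]
where $(u_+,u_-)$ is fixed and satisfies \eqref{conc}. By \eqref{shift}, their eigenvalues are $E(1+o(1))$. Since $H$ commutes with complex conjugation, we can take $u$ real, and then $u_-=\overline{u_+}$. As $\xi_0/|\xi_0|\to\ve/|\ve|$, the semiclassical measure of this sequence is
\[
|u_+(y)|^2dx\otimes\big(\delta_{\ve/|\ve|}+\delta_{-\ve/|\ve|}\big).
\]
By \eqref{conc}, it converges to the measure in the theorem as $A\to\infty$.

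Almost surely, all this holds simultaneously for every primitive $\vf$, every rational $a$ and every large integer $A$. A diagonal argument shows that the set of semiclassical measures of $H$ is weakly closed. This gives the conclusion for all rational $a$, and then for all real $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
(1) A geodesic which is not closed is dense, so we may assume that $W$ vanishes on a closed geodesic. The eigenfunctions of Theorem \ref{t2} then satisfy
\[
\|We^{-itH}u_n\|_{L^2((0,T)\times\TT^2)}=T^{1/2}\|Wu_n\|\to0 .
\]
They converge weakly to zero, so their distance from any closed subspace of finite codimension tends to zero. Hence \eqref{obs} fails on that subspace.

(2) For large integers $E$, the divisor bound gives \eqref{count} with $\eta=E^{1/4}$. By Proposition \ref{p:comp} and the Borel--Cantelli lemma, almost surely \eqref{res} holds at $z=E+iE^{1/4}$ for all large $E$. This event does not depend on $W$ or $T$.

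If $W$ vanishes identically on no geodesic, we have the classical estimate
\begin{equation}\label{gcc}
\|v\|\le CE^{-1/2}\|(-\Delta-E)v\|+C\|Wv\|,\qquad E\gg1 .
\end{equation}
Indeed, a sequence violating it would have a semiclassical measure which is an invariant probability measure supported over $\{W=0\}$; see \cite[\S2]{BG}.

Let $\tau$ be large, $E=\lfloor\tau\rfloor$, and let $u$ be in the domain of $H$. Put $f=(H-s(z)-z)u$ and $v=(-\Delta-z)^{-1}f$. By \eqref{shift} and \eqref{res},
\[
\|f\|\le\|(H-\tau)u\|+3\eta\|u\|,\qquad
\|u-v\|\le C\eta^{-1-c_0/6}\|f\|,\qquad\|(-\Delta-E)v\|\le\|f\| .
\]
Inserting these in \eqref{gcc} and absorbing the term $C\eta^{-c_0/6}\|u\|$ gives
\[
\|u\|\le C\tau^{-1/4}\|(H-\tau)u\|+C\|Wu\| .
\]
Now let $u$ belong to the spectral subspace $\{H\ge\Lambda\}$, with $\Lambda$ large. For $\tau\le\Lambda/2$ we have $\|u\|\le2\Lambda^{-1}\|(H-\tau)u\|$. So, for every real $\tau$,
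\[
\|u\|\le C\Lambda^{-1/4}\|(H-\tau)u\|+C\|Wu\| .
\]
As in \cite{BZ0}, apply this to the Fourier transform in time of $\chi(t)e^{-itH}u$, where $0\neq\chi\in C_c^\infty(0,T)$. Plancherel's theorem gives
\[
\|\chi\|_{L^2}\|u\|\le C\Lambda^{-1/4}\|\chi'\|_{L^2}\|u\|+C\|\chi We^{-itH}u\|_{L^2((0,T)\times\TT^2)} .
\]
For large $\Lambda$ the first term on the right can be absorbed.
\end{proof}

\section{Integrable potentials: proof of Theorem \ref{t3}}

Here the trapping is done by an eigenfunction with small $L^2$ norm and large $L^{p'}$ norm. A potential which is small in $L^p$ scatters it into the force needed to hold a beam on $\{x_1=0\}$.

\begin{lem}\label{l:step}
Suppose that \eqref{zyg} fails for $q=p'$. Let $V_0$ be a real trigonometric polynomial and let $\epsilon>0$. There are a real trigonometric polynomial $V_1=c_1+\operatorname{div}Z$, with $c_1$ constant, a number $E$ and a smooth normalized $u$ such that
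\[
\begin{gathered}
\|V_1\|_{L^p}+|c_1|+\|Z\|_{L^\infty}\le\epsilon,\\
\|(-\Delta+V_0+V_1-E)u\|\le\epsilon,\qquad\int\sin^2(x_1/2)|u|^2\le\epsilon .
\end{gathered}
\]
\end{lem}

\begin{proof}
Choose a real trigonometric polynomial $\chi(x_1)$ with $\int\chi^2=2$ and $\int\sin^2(x_1/2)\chi^2\le\epsilon/2$. Let $\overline V_0(x_1)$ be the average of $V_0$ in $x_2$, and put
\[
F=\chi''-\overline V_0\chi,\qquad c=\tfrac12\int F\chi .
\]

Let $\epsilon'>0$ be small. By hypothesis there is a real $\varphi$ with $-\Delta\varphi=n\varphi$, $\|\varphi\|_{L^2}\le\epsilon'$, and $\|\varphi\|_{L^{p'}}$ as large as we wish. Replacing $\varphi$ by $\varphi(x_1+x_2,x_1-x_2)$ doubles $n$ and preserves all norms, so we may assume that $n$ is not a square. By duality there is a bounded real $w$, supported in $\{|\varphi|\ge1\}$, with $\int w\varphi=1$ and $\|w\|_{L^p}$ as small as we wish. Approximating $w/\varphi$ in $L^p$ and normalizing, we obtain a real trigonometric polynomial $b$ with
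\[
\int b\varphi^2=1,\qquad\|b\|_{L^p}+\|b\varphi\|_{L^p}\le\epsilon' .
\]

Write $f_k(x)=f(kx)$ and $\bar b=\int b$. Let $m,k\to\infty$ along solutions of Pell's equation $m^2-nk^2=1$, and set
\[
E=m^2,\qquad u=\chi\cos mx_2+\varphi_k,\qquad V_1=(b\varphi)_kF\cos mx_2-cb_k .
\]
Then $\|V_1\|_{L^p}\le C\epsilon'$, with $C$ depending only on $\chi$ and $V_0$, and $V_1$ is bounded uniformly in $k$. Expanding,
\[
(-\Delta+V_0+V_1-E)u=(V_0-1)\varphi_k-c\bar b\chi\cos mx_2+\mathcal R,
\]
where
\[
\begin{split}
\mathcal R={}&(V_0-\overline V_0)\chi\cos mx_2+\Big[\big((b\varphi^2)_k-1\big)F-c(b_k-\bar b)\chi\Big]\cos mx_2\\
&+(b\varphi)_k\big(\tfrac12F\chi-c\big)+\tfrac12(b\varphi)_kF\chi\cos2mx_2 .
\end{split}
\]
The two terms preceding $\mathcal R$ have norm at most $C\epsilon'$.

The function $\mathcal R$ has a bounded number of Fourier modes, with bounded coefficients. The frequencies $\xi$ of its four terms are, respectively,
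\[
(l,\,l'\pm m),\ l'\ne0;\qquad k\zeta+(l,\pm m),\ \zeta\ne0;\qquad k\zeta+(l,0),\ l\neq0;\qquad k\zeta+(l,\pm2m),
\]
with $l,l'\in\ZZ$ and $\zeta\in\ZZ^2$ bounded. In each case $||\xi|^2-E|\to\infty$:
\begin{itemize}
\item In the first case, $|\xi|^2-E=\pm2l'm+O(1)$.
\item In the second and fourth, $k^{-2}(|\xi|^2-E)$ tends to $|\zeta|^2\pm2\sqrt n\,\zeta_2$ and to $|\zeta|^2+3n\pm4\sqrt n\,\zeta_2$. These limits are non-zero because $\sqrt n$ is irrational.
\item In the third, $|\xi|^2-E=k^2(|\zeta|^2-n)+2kl\zeta_1+l^2-1$, and $|\zeta|^2=n$ forces $\zeta_1\ne0$.
\end{itemize}
Hence $(-\Delta-E)^{-1}\mathcal R\to0$ in $L^2$. Subtracting this function from $u$ removes $\mathcal R$ up to an error $o(1)$.

Finally, all frequencies of $V_1+c\bar b$ tend to infinity, so $V_1=-c\bar b+\operatorname{div}Z$ with $\|Z\|_{L^\infty}\to0$. Taking $\epsilon'$ small, then $k$ large, and normalizing $u$ proves the lemma.
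\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Apply Lemma \ref{l:step} repeatedly, with parameters $\epsilon_j\le2^{-j}$, taking for $V_0$ the sum of the potentials already constructed. We obtain $V_j$, $E_j$ and $u_j$. The sum $V=\sum V_j$ belongs to $L^p$. It is a constant plus the divergence of a continuous vector field, so it is form bounded with relative bound zero.

The operators $H_j=-\Delta+V_1+\dots+V_j$ converge to $H=-\Delta+V$ as maps $H^1\to H^{-1}$. If the $\epsilon_j$ decrease fast enough, then
\[
\|(H-E_j-i)^{-1}-(H_j-E_j-i)^{-1}\|\to0 .
\]
The functions $\tilde u_j=(H-E_j-i)^{-1}(H_j-E_j-i)u_j$ therefore satisfy $\|\tilde u_j-u_j\|\to0$ and $\|(H-E_j)\tilde u_j\|\to0$. So $e^{-itH}\tilde u_j=e^{-itE_j}u_j+o(1)$ on bounded time intervals. If $W$ is continuous and vanishes on $\{x_1=0\}$, then $\|Wu_j\|\to0$, and \eqref{obs} fails.

For $p=1$ the hypothesis holds, because circles can contain arbitrarily many lattice points and so \eqref{zyg} fails for $q=\infty$.
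\end{proof}

\appendix
\section{Sums of two squares near a square}

Let $r(n)=\#\{\xi\in\ZZ^2:|\xi|^2=n\}$. In this appendix $p$ denotes a prime, $\ell=\log M$, and $\EE_m$ is the average over $M<m\le2M$.

We use Henriot's uniform version of the Nair--Tenenbaum bound \cite[Theorem 5 and its corollaries]{He}, in the following special case. If $F\ge0$ is multiplicative and bounded by the divisor function, and $0<|d|\le M^{3/2}$, then
\begin{equation}\label{hen}
\EE_mF(m^2+d)\le C\prod_{p\mid2d}\Big(1+\frac1p\Big)^C\exp\sum_{p\le M,\ p\nmid2d}\frac{(F(p)-1)\big(1+(\frac{-d}p)\big)}p .
\end{equation}
The product is $\ell^{o(1)}$, and $\sum_{p\mid2d}1/p=o(\log\ell)$.

Take $F=(r/4)^\theta$ with $0\le\theta\le1$, where $r^0$ means $1_{r>0}$. For odd $p$ we have $F(p)=2^{\theta-1}(1+(\frac{-1}p))$. Discarding the primes $p\equiv3\pmod4$, whose contribution is non-positive, gives
\begin{equation}\label{a1}
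\EE_m\,r(m^2+d)^\theta\le\ell^{\,2^\theta-1+o(1)},\qquad0<|d|\le M^{3/2}.
\end{equation}
By the Siegel--Walfisz theorem, $\sum_{p\le M}\chi(p)/p=o(\log\ell)$ uniformly for non-principal characters $\chi$ of modulus at most $\ell^{200}$. Expanding the summand in \eqref{hen} therefore gives
\begin{equation}\label{a2}
\EE_m\,r(m^2+d)^\theta\le\ell^{\,2^{\theta-1}-1+o(1)},\qquad|d|\le\ell^{150},\quad d\text{ not a square}.
\end{equation}
Here negative $d$ count as non-squares. When $-d$ is a square, the exponent improves to $2^\theta-2$.

For $\theta=1$, \eqref{a1} also holds when $d=0$, since there are $O(M\log M)$ Pythagorean triples with hypotenuse at most $2M$. By positivity, all these bounds remain true with $m^2$ replaced by $q^2m^2$, for fixed $q$.

\begin{proof}[Proof of Lemma \ref{l:arith}]
The map $\xi\mapsto(\xi\cdot\ve,\xi\cdot\vf)$ is injective and multiplies $|\xi|^2$ by $q$. So the number of $\xi$ with $||\xi|^2-E|\le tR$ is at most
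\[
N_m(t)=\sum_{d\in S_t}r(q^2m^2+d),\qquad S_t=\{d\in\ZZ:\ |d-q^2k^2|\le tqR\}.
\]
For $t\ge1$ the set $S_t$ has $O(tk)$ elements. It contains $O(t)$ squares, because $n^2\in S_t$ with $n\ge0$ implies $|n-qk|\le2qt$. Below, probabilities refer to the uniform choice of $m$.

\emph{The gap condition.} By \eqref{a2} with $\theta=0$, the probability that $r(q^2m^2+d)>0$ for some non-square $d\in S_{\log\ell}$ is at most $k\ell^{-1/2+o(1)}\to0$. For the remaining $m$, every eigenvalue of $P$ in a fixed interval $[-t,t]$ has the form
\[
\frac{n^2-q^2k^2}{qR}=\frac{n-qk}q+O\Big(\frac{t^2}k\Big),\qquad n\in\ZZ .
\]
This is \eqref{gap}.

\emph{The counting condition.} Let $t$ run over powers of two. By \eqref{a1} and \eqref{a2} with $\theta=1$, we have the following bounds on the mean contributions to $N_m(t)$:
\begin{itemize}
\item from non-squares, for $t\le\ell^{100}$: at most $tk\ell^{o(1)}$;
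\item from non-squares, for $\ell^{100}<t\le M$: at most $tk\ell^{1+o(1)}$;
\item from squares, for $\ell^{0.03}<t\le M$: at most $t\ell^{1+o(1)}$.
\end{itemize}
Each of these is at most $t^{1.05}\ell^{0.9986}$. By Markov's inequality and a union bound over $t$, with probability $1-o(1)$ all these contributions are at most $t^{1.1}\ell^{0.999}$.

It remains to treat the squares for $t\le\ell^{0.03}$, and the range $t>M$. The $O(\ell^{0.03})$ squares in $S_{\ell^{0.03}}$ are non-zero. For each of them, \eqref{a1} with $\theta=1/2$ shows that $r(q^2m^2+d)>\ell^{0.9}$ has probability at most
\[
\ell^{\sqrt2-1-0.45+o(1)}\le\ell^{-0.035}.
\]
So, with probability $1-o(1)$, they contribute $O(t\ell^{0.9})$. For $t>M$ the divisor bound gives $N_m(t)\le t^{1.1}$.

Altogether, for all but $o(M)$ values of $m$ we have $N_m(t)\le C\ell^{0.999}t^{1.1}$ for every $t\ge1$. Since $R^{2-c_0}\ge\ell^{0.9992}$ for large $M$, this gives \eqref{count}.
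\end{proof}

\end{document}
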